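\documentclass[leqno,10pt]{amsart}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\e}{\varepsilon}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\E}{\mathbb{E}_\e}
\newcommand{\PP}{\mathbb{P}_\e}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}

\title[The linearized Boltzmann equation by the maximum principle]{Long time derivation of the linearized Boltzmann equation from hard spheres: a proof by the maximum principle}
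\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that the linearized Boltzmann equation governs, at all times, the covariance of the equilibrium fluctuations of a hard sphere gas in the Boltzmann--Grad limit. The theorem is due to Bodineau, Gallagher, Saint-Raymond and Simonella, and was reproved by Le Bihan. We write the fluctuation field as the divergence of a function of one tagged particle and its background. This function solves a Liouville equation with a source and obeys a maximum principle. As a result, no collision trees, cluster expansions or conditioning of the initial data are needed. The proof covers every dimension $d\geq2$, gives an error which is a power of the diameter $\e$ at fixed time, and reaches times of order $\log|\log\e|$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Take about $\e^{1-d}$ hard spheres of diameter $\e$ in a periodic box of dimension $d$. As $\e\to0$ they fill a vanishing fraction of the volume, while each of them keeps colliding at a rate of order one. Lanford \cite{Lanford} derived the Boltzmann equation in this limit, for a fraction of the mean free time (see also \cite{CIP,GST}).

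At equilibrium, van Beijeren, Lanford, Lebowitz and Spohn \cite{BLLS} considered two linear problems. The first is the motion of a tagged particle. The relevant density with respect to the Gibbs measure is bounded, and stays so. Lanford's argument can therefore be restarted, and the linear Boltzmann equation holds for all times; rates were obtained in \cite{BGS1,Fougeres}. The second problem is the covariance of the fluctuation field, which leads to the linearized Boltzmann equation. Here the density is a sum over all particles and has no uniform bound, and the result of \cite{BLLS} was limited to short times.

This limitation was lifted in \cite{BGS2} for $d=2$ and in \cite{BGSS1} for $d\geq3$. The proof in \cite{BGSS1} combines an expansion in collision trees, stopping rules on two time scales, a conditioning of the initial data, cluster expansions in $L^2$, and the bound of \cite{BFK} on collision numbers in billiards. Le Bihan \cite{LB1} replaced the last ingredient by a second conditioning and a dynamical cumulant expansion, and then treated other potentials \cite{LB2}. The fluctuations were shown to be Gaussian in \cite{BGSS2}. Away from equilibrium, Deng, Hani and Ma \cite{DHM} derived the Boltzmann equation for long times, and the preprint \cite{OAI} builds on their diagram estimates to study fluctuations in $\R^3$. All these long time results on fluctuations rest on expansions over collision histories, including histories with recollisions.

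We show here that the second problem of \cite{BLLS} can be handled like the first. An exact identity (Proposition \ref{prop:key}) turns it into a tagged particle problem in which the tag may be handed to a collision partner, and this problem has a bounded solution.

\subsection{Definition of the system}
Fix $d\geq2$ and put $\Lambda:=\R^d/\mathbb{Z}^d$ and $\mathbb{D}:=\Lambda\times\R^d$. A particle is a point $z=(x,v)\in\mathbb{D}$, and we write $Z_n=(z_1,\dots,z_n)=(X_n,V_n)$. A configuration is \emph{admissible} if it belongs to
\[
\cD^n_\e:=\big\{Z_n\in\mathbb{D}^n:\ d(x_i,x_j)>\e\text{ for }i\neq j\big\}.
\]
For fixed $\e$ this set is empty when $n$ is large, so all sums over particle numbers are finite.

Particles fly freely between collisions. When two of them, with velocities $v,v_*$, reach relative position $\e\eta$ with $\eta\in\Sp^{d-1}$, their velocities become
\begin{equation}\label{eq:scat}
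v':=v+\big((v_*-v)\cdot\eta\big)\eta,\qquad v_*':=v_*-\big((v_*-v)\cdot\eta\big)\eta.
\end{equation}
By Alexander's theorem \cite{Alexander,CIP}, almost every initial configuration has a trajectory defined for all times, with finitely many collisions in bounded intervals, all binary and non-grazing. The resulting flow $\Phi^t$ preserves the Lebesgue measure and the kinetic energy.

Let $M(v):=(2\pi)^{-d/2}e^{-|v|^2/2}$, $dm(z):=M(v)\,dx\,dv$ and $\mu:=\e^{1-d}$. The random configuration $\bZ$ has the grand canonical Gibbs law $\PP$, given by
\begin{equation}\label{eq:gibbs}
\E[F(\bZ)]:=\frac1{\mathcal{Z}_\e}\sum_{n\geq0}\frac{\mu^n}{n!}\int_{\cD^n_\e}F\,dm^{\otimes n},
\end{equation}
where $\mathcal{Z}_\e$ makes $\E[1]=1$. The process $\bZ(t):=\Phi^t\bZ$ is stationary.

\subsection{Convergence to the linearized Boltzmann equation}
The fluctuation field tested against $g:\mathbb{D}\to\R$ is
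\[
\zeta^t_\e(g):=\mu^{-1/2}\Big(\sum_{z\in\bZ(t)}g(z)-\E\sum_{z\in\bZ}g(z)\Big).
\]
On $\Sp^{d-1}\times\R^d$ consider the measure $db_v:=((v_*-v)\cdot\eta)_+M(v_*)\,d\eta\,dv_*$. Its mass $\nu(v)$ is at most $C(1+|v|)$. The linearized Boltzmann operator is $\cL:=\cL_0+\cL_1$, where
\[
\cL_0g(v):=\int\big(g(v')-g(v)\big)\,db_v,\qquad \cL_1g(v):=\int\big(g(v_*')-g(v_*)\big)\,db_v.
\]
It is classical (see \cite[Chapter 7]{CIP}) that $L:=-v\cdot\nabla_x+\cL$ generates a contraction semigroup on $L^2(m)$, and that its domain contains every $g$ such that $\nu g$ and $v\cdot\nabla_xg$ are in $L^2(m)$. This fact and Alexander's theorem, both needed to state the result, are all that we take from the literature.

\begin{theorem}\label{thm:main}
For all $g,h\in L^2(m)$ and all $t\geq0$,
\[
\lim_{\e\to0}\E\big[\zeta^t_\e(h)\zeta^0_\e(g)\big]=\big\langle h,e^{tL}g\big\rangle,
\]
where $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(m)$.
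\end{theorem}

This is \cite[Theorem 1.1]{BGSS1} and \cite[Theorem 1.2]{LB1}. We deduce it from a quantitative statement. Let $\|\cdot\|_2$ be the norm of $L^2(m)$, and let $\|g\|$ be the sum of $\sup|g|$ and of the Lipschitz constant of $g$ in $x$, taken uniformly in $v$.

\begin{theorem}\label{thm:rate}
There are constants $C\geq3$ and $\e_0>0$, depending only on $d$, such that for all $\e<\e_0$, all $T\geq1$, all $h\in L^2(m)$ and all Borel functions $g$ with $\|g\|<\infty$,
\begin{equation}\label{eq:rate}
\sup_{t\in[0,T]}\Big|\E\big[\zeta^t_\e(h)\zeta^0_\e(g)\big]-\big\langle h,e^{tL}g\big\rangle\Big|\leq C\,\e^{\exp(-CT)}\,\|h\|_2\,\|g\|.
\end{equation}
In particular the error vanishes for $T=c\log|\log\e|$ with $0<c<1/C$.
\end{theorem}

\begin{remark}
In \cite[Theorem 1.3]{LB1} the same error is bounded, with stronger norms on $g$ and $h$, by $C\big(CT^{3/2}\theta^{1/2}+(CT)^{2^{T/\theta}}\e^\alpha\big)$ for $T>1$ and $\theta<1/(C'T^2)$. That bound follows from \eqref{eq:rate}, with any $\alpha\in(0,1)$ and $C'=2C/\log2$. Indeed, if $|\log\e|\leq2^{T/\theta}$, then $(CT)^{2^{T/\theta}}\e^\alpha\geq1$. Otherwise $e^{-CT}|\log\e|\geq2^{T/(2\theta)}\geq1/(2\theta)$, so that $\e^{\exp(-CT)}\leq e^{-1/(2\theta)}\leq\theta^{1/2}$.
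\end{remark}

\noindent\textbf{Notations.} The letter $C$ denotes constants depending only on $d$, and $\e$ is small in terms of $d$ alone. We fix $T\geq1$ and normalize $\|g\|\leq1$ and $\|h\|_2\leq1$. We set
\begin{equation}\label{eq:param}
R:=(8d\,|\log\e|)^{1/2},\qquad\chi(v):=\ind_{|v|\leq R},\qquad\lambda:=2\sup_{|v|\leq R}\nu(v)\leq CR,\qquad A:=e^{\lambda T}.
\end{equation}
We denote by $\kappa$ the product of $\mu$ and the volume of a ball of radius $\e$; thus $\kappa\leq C\e\leq\frac12$. The configurations obtained from $Z$ by adding and by removing a particle $z$ are written $Z+z$ and $Z-z$. \emph{Functions on $\cD^n_\e$ are always extended by zero to $\mathbb{D}^n$.}

\subsection{Strategy of the proof}
Let $D$ be the operator which measures the effect on an observable of adding one particle. Its adjoint $D^*$, a divergence, acts on functions $\rho(z;Z)$ of a tagged particle $z$ and a background $Z$. Up to a small error, $\mu^{1/2}\zeta_\e^0(g)$ is the divergence of the bounded function $\rho(z;Z)=g(z)$. We let $\rho$ evolve instead of $D^*\rho$.

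The Liouville operator $\cT$ does not commute with $D^*$, but the commutator is again a divergence:
\[
\cT D^*\rho=D^*(\cT\rho-B\rho).
\]
Here $B$ is a collision integral which passes the tag to the collision partner. It is bounded in $L^\infty$ apart from a factor $\nu(v)$. We therefore solve $\cT\rho=\chi B\rho$ and obtain $|\rho|\leq A$, whatever the number of recollisions. For fixed $T$ the number $A$ grows more slowly than any negative power of $\e$, and the cutoff $\chi$ costs only a Gaussian tail.

All marginals of $\rho$ are then bounded by $A$. They solve the BBGKY hierarchy, which produces $\cL_0$ in the limit, with one more term coming from $B$, which produces $\cL_1$. We estimate their distance to the limit only at configurations whose backward free flow has no collision, and use the bound $A$ everywhere else. A short time estimate loses a weight, interpolation with the bound $A$ restores it, and we iterate.

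To our knowledge the commutator identity and the resulting maximum principle are new. The other ideas are borrowed, although we prove what we use. The operators $D$ and $D^*$ come from the calculus of point processes \cite{NZ,LP}. The Poincar\'e inequality of Section \ref{sec:static} goes back to \cite{BCC}, and we follow the method of \cite{KL,BCDP}. Restarting Lanford's argument from a uniform bound is the idea of \cite{BLLS}; our interpolation takes the place of the pruning in \cite{BGS1,Fougeres}. Good configurations are used as in \cite{Lanford,GST}, and a time dependent weight as in \cite{Ukai}.

Section \ref{sec:tag} constructs $\rho$ and splits the covariance into a principal part and two errors. The errors are bounded in Section \ref{sec:static}. Section \ref{sec:geom} contains the one geometric estimate, and Section \ref{sec:main} identifies the principal part.

\section{Tagged Liouville equation and decomposition of the covariance}\label{sec:tag}

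\subsection{Transport with a source}
This subsection recalls the computation behind the BBGKY hierarchy (compare \cite{CIP,Spohn,Simonella}). Functions are measurable and, for fixed $\e$, bounded by a polynomial in the velocities. For $u,S$ on $[0,T]\times\cD^n_\e$ we write $\cT u=S$ if, for almost every $Z_n$,
\begin{equation}\label{eq:mild}
u(t,\Phi^tZ_n)=u(0,Z_n)+\int_0^tS(s,\Phi^sZ_n)\,ds\qquad\text{for all }t\in[0,T].
\end{equation}
Given $u(0)$ and $S$, this formula defines $u$ along almost every trajectory. The values at collision times define the \emph{trace} $u_{ij}$ on the face $x_j-x_i=\e\eta_{ij}$, $\eta_{ij}\in\Sp^{d-1}$. The trace is invariant under the scattering of $(v_i,v_j)$, and is set to zero where another pair overlaps.

We fix the meaning of pointwise statements once and for all. A \emph{free line} is a curve $t\mapsto(t,X_n+tV_n,V_n)$ in $[0,T]\times\mathbb{D}^n$. Trajectories consist of finitely many pieces of free lines, and both flows preserve the Lebesgue measure. A property therefore holds along almost every trajectory exactly when it holds along the admissible pieces of almost every free line, endpoints included. Moreover, the map sending a time and a point of a face to the initial point of the free line through them has Jacobian $\e^{d-1}|(v_j-v_i)\cdot\eta_{ij}|$, which is positive almost everywhere. Such a property thus holds at almost every point of $[0,T]$ times each face. In particular, traces are defined almost everywhere and inherit the bounds satisfied by $u$ along free lines. Pointwise bounds are always meant in this sense.

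Along a free line, \eqref{eq:mild} says that $u$ has derivative $S$, except for jumps between $0$ and $u_{ij}$ when the line enters or leaves $\cD^n_\e$. By Fubini's theorem and the Jacobian above,
\begin{equation}\label{eq:weak}
(\partial_t+V_n\cdot\nabla_{X_n})u=S+\sum_{i<j}u_{ij}\,(v_j-v_i)\cdot\eta_{ij}\;\delta\big(d(x_i,x_j)-\e\big)
\end{equation}
in the sense of distributions on $(0,T)\times\mathbb{D}^n$. Conversely, suppose that $u$ vanishes outside $\cD^n_\e$ and satisfies \eqref{eq:weak} with scattering invariant functions $u_{ij}$. Reading \eqref{eq:weak} along free lines shows that $\cT u=S$ and that the $u_{ij}$ are the traces of $u$. (We always take the version of $u$ which is continuous in time with values in $L^1(m^{\otimes n})$.)

For a function $u$ of $k+1$ particles and $i\leq k$, define
\begin{align*}
Iu(Z_k)&:=\int u(Z_k,z)\,dm(z),\\
\cC_iu(Z_k)&:=\int_{\Sp^{d-1}\times\R^d}u(Z_k,x_i+\e\eta,v_*)\,(v_*-v_i)\cdot\eta\;M(v_*)\,d\eta\,dv_*,
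\end{align*}
where the second formula uses the trace.

\begin{lemma}\label{lem:bbgky}
Let $k\geq0$ and $p\geq1$. Suppose that $\cT u=S$ on $\cD_\e^{k+p}$ and that $u$ is symmetric in its last $p$ particles. Then the traces of $I^pu$ are the integrals of the traces of $u$, and
\[
\cT I^pu=I^pS+\frac p\mu\sum_{i=1}^k\cC_iI^{p-1}u.
\]
\end{lemma}

\begin{proof}
We argue by induction on $p$, integrating \eqref{eq:weak} against $m^{\otimes p}$ in the last $p$ particles. Their transport terms vanish by periodicity. A face with $i<j\leq k$ gives a term of the same form with $I^pu_{ij}$, which is still scattering invariant. A face with $i\leq k<j$ gives $\e^{d-1}\cC_iI^{p-1}u$, by symmetry and the statement on the traces of $I^{p-1}u$; there are $p$ choices of $j$. A face with $k<i<j$ gives zero, because scattering preserves $u_{ij}$ and $M(v_i)M(v_j)\,dv_i\,dv_j$ and reverses the sign of $(v_j-v_i)\cdot\eta_{ij}$. We have obtained \eqref{eq:weak} for $I^pu$ with the announced source.
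\end{proof}

\subsection{Adding a particle}
A \emph{tagged function} $u(z;Z)$ is a family $(u_n)_{n\geq1}$ of functions on $\cD^n_\e$ which are symmetric in all particles but the first. By our convention $u(z;Z)=0$ unless $Z+z$ is admissible. Shifting the index $n$ in \eqref{eq:gibbs} gives the Georgii--Nguyen--Zessin formula
\begin{equation}\label{eq:gnz}
\E\sum_{z\in\bZ}u(z;\bZ-z)=\mu\,\E\int u(z;\bZ)\,dm(z).
\end{equation}
For a symmetric function $F$ of the configuration, let $DF$ be the tagged function equal to $F(Z+z)-F(Z)$ when $Z+z$ is admissible. For a tagged function $u$, let
\begin{equation}\label{eq:div}
D^*u(Z):=\sum_{z\in Z}u(z;Z-z)-\mu\int u(z;Z)\,dm(z).
\end{equation}
Applying \eqref{eq:gnz} to $F(Z+z)u(z;Z)$ shows that these operators are adjoint:
\begin{equation}\label{eq:adj}
\E[F\,D^*u]=\mu\,\E\int DF(z;\bZ)\,u(z;\bZ)\,dm(z).
\end{equation}
In particular $\E[D^*u]=0$.

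\subsection{The tagged equation}
Write $\tilde u(z_1,\dots,z_{n+1}):=u(z_{n+1};z_1,\dots,z_n)$ for the function with the tag in the last position, and put $Bu:=\cC_1\tilde u$. Explicitly,
\begin{equation}\label{eq:B}
Bu(z;Z)=\int_{\Sp^{d-1}\times\R^d}u\big((x+\e\eta,v_*);Z+z\big)\,(v_*-v)\cdot\eta\;M(v_*)\,d\eta\,dv_*.
\end{equation}
The whole proof depends on the following identity.

\begin{prop}\label{prop:key}
If $u$ and $S$ are tagged functions and $\cT u=S$, then
\[
\cT D^*u=D^*(S-Bu).
\]
\end{prop}

\begin{proof}
The flow commutes with permutations, so $\cT$ acts term by term on the sum in \eqref{eq:div}. The integral in \eqref{eq:div} is $I\tilde u$, to which we apply Lemma \ref{lem:bbgky} with $p=1$. Since $\cC_i\tilde u(Z)=Bu(z_i;Z-z_i)$, we find
\[
\cT D^*u(Z)=D^*S(Z)-\sum_{z\in Z}Bu(z;Z-z).
\]
The last sum equals $D^*Bu(Z)$, because $\int Bu(z;Z)\,dm(z)=0$. Indeed, the substitution $(v,v_*)\mapsto(v',v_*')$ in this integral preserves the trace of $u$ and $M(v)M(v_*)\,dv\,dv_*$, and reverses the sign of $(v_*-v)\cdot\eta$.
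\end{proof}

In what follows $\chi$ is evaluated at the velocity of the tagged particle.

\begin{prop}[Maximum principle]\label{prop:max}
There is a tagged function $\rho$ such that
\begin{equation}\label{eq:rho}
\cT\rho=\chi B\rho,\qquad\rho(0,z;Z)=g(z)\ \text{ for admissible }Z+z,
\end{equation}
and $|\rho(t)|\leq e^{\lambda t}\leq A$ on $[0,T]$, traces included.
\end{prop}

\begin{proof}
The source for $\rho_n$ involves only $\rho_{n+1}$, and $\rho_n=0$ for large $n$. So \eqref{eq:mild} defines $\rho_n$ by downward induction on $n$. If $|\rho_{n+1}(t)|\leq e^{\lambda t}$, the source for $\rho_n$ is bounded by $2\chi\nu e^{\lambda t}\leq\lambda e^{\lambda t}$. Hence $|\rho_n(t)|\leq1+\int_0^t\lambda e^{\lambda s}ds=e^{\lambda t}$.
\end{proof}

For $k\geq1$ define the marginals
\[
f_k(t,Z_k):=\E\big[\rho(t,z_1;\bZ+z_2+\dots+z_k)\big]=\frac1{\mathcal{Z}_\e}\sum_{p\geq0}\frac{\mu^p}{p!}\,I^p\rho_{k+p}(t,Z_k).
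\]
Apply Lemma \ref{lem:bbgky} to each term, and note that $B$ commutes with the integration of background particles. This gives
\begin{equation}\label{eq:hier}
\cT f_k=\sum_{i=1}^k\cC_if_{k+1}+\chi(v_1)\,\cC_1\tilde f_{k+1},\qquad|f_k|\leq A.
\end{equation}
By \eqref{eq:gnz}, the mean number of particles of $\bZ$ within distance $\e$ of a given point is at most $\kappa$. If $Z_k$ is admissible, it therefore overlaps $\bZ$ with probability at most $k\kappa$, and
\begin{equation}\label{eq:init}
|f_k(0,Z_k)-g(z_1)|\leq k\kappa.
\end{equation}

\subsection{Decomposition of the covariance}
Put $w:=(1-\chi)B\rho$. Proposition \ref{prop:key} gives $\cT D^*\rho=-D^*w$, that is, almost surely,
\[
D^*\rho(0,\bZ)=D^*\rho(t,\bZ(t))+\int_0^tD^*w(s,\bZ(s))\,ds.
\]
We multiply by $\mu^{-1/2}\zeta^t_\e(h)$, take expectations and use stationarity. The result is
\begin{equation}\label{eq:decomp}
\E\big[\zeta^t_\e(h)\zeta^0_\e(g)\big]=G^{\rm main}_\e(t)+G^{\rm stat}_\e(t)+G^{\rm vel}_\e(t).
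\end{equation}
The principal part is
\[
G^{\rm main}_\e(t):=\mu^{-1/2}\,\E\big[\zeta^0_\e(h)\,D^*\rho(t)\big]=\langle h,f_1(t)\rangle,
\]
where we used \eqref{eq:adj} and $D\zeta^0_\e(h)=\mu^{-1/2}h(z)$. The two errors come from the exclusion at time zero and from the velocity cutoff:
\begin{align*}
G^{\rm stat}_\e(t)&:=\E\Big[\zeta^t_\e(h)\big(\zeta^0_\e(g)-\mu^{-1/2}D^*\rho(0)\big)\Big],\\
G^{\rm vel}_\e(t)&:=\mu^{-1/2}\int_0^t\E\big[\zeta^{t-s}_\e(h)\,D^*w(s)\big]\,ds.
\end{align*}

\section{Variance estimates}\label{sec:static}

Here we bound the two errors in \eqref{eq:decomp}.

\begin{prop}\label{prop:errors}
For every $\psi\in L^2(m)$ and every $t$,
\begin{equation}\label{eq:L2}
\E\big[\zeta^t_\e(\psi)^2\big]\leq2\|\psi\|_2^2.
\end{equation}
Moreover $|G^{\rm stat}_\e(t)|+|G^{\rm vel}_\e(t)|\leq CTA\,\e$ for $t\in[0,T]$.
\end{prop}

Both statements follow from a Poincar\'e inequality. For a tagged function, let $\|u\|_*^2:=\mu\,\E\int u(z;\bZ)^2\,dm(z)$.

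\begin{lemma}\label{lem:poincare}
Every symmetric $F\in L^2(\PP)$ satisfies $\operatorname{Var}(F)\leq2\|DF\|_*^2$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:errors}]
The bound \eqref{eq:L2} is the lemma for $F=\zeta^0_\e(\psi)$, together with stationarity.

Next, $F:=\zeta^0_\e(g)-\mu^{-1/2}D^*\rho(0)$ is centered, and differs by a constant from
\[
\mu^{1/2}\int g(z)\,\ind_{\bZ+z\text{ admissible}}\,dm(z).
\]
Adding a particle to $\bZ$ changes the indicator only for $x$ in a ball of radius $\e$. Hence $|DF|\leq\mu^{-1/2}\kappa$ and $\E[F^2]\leq2\kappa^2$. By the Cauchy--Schwarz inequality, $|G^{\rm stat}_\e(t)|\leq2\kappa$.

Finally, Proposition \ref{prop:max} gives $|w|\leq\psi_R:=2A(1-\chi)\nu$, and
\begin{equation}\label{eq:tail}
\|\psi_R\|_2\leq CAe^{-R^2/8}=CA\,\e^d.
\end{equation}
By \eqref{eq:div} and \eqref{eq:gnz} we have $|D^*w|\leq\mu^{1/2}\zeta^0_\e(\psi_R)+2\mu\int\psi_R\,dm$, so the norm of $D^*w$ in $L^2(\PP)$ is at most $4\mu\|\psi_R\|_2$. Thus $|G^{\rm vel}_\e(t)|\leq CTA\mu^{1/2}\e^d\leq CTA\,\e$.
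\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:poincare}]
The number of particles is bounded, so $D$ is a bounded operator by \eqref{eq:gnz}. Its kernel consists of the constants. Let $F$ be bounded, $u:=DF$, and $u_z(y;Z):=u(y;Z+z)-u(y;Z)$. When $Z+z$ is admissible, \eqref{eq:div} gives
\[
D^*u(Z+z)-D^*u(Z)=u(z;Z)+D^*u_z(Z).
\]
We use \eqref{eq:adj} twice, first for the function $D^*u$, then for the function $u(z;\cdot)$ at fixed $z$:
\[
\E\big[(D^*u)^2\big]=\|u\|_*^2+\mu^2\,\E\iint u_y(z;\bZ)\,u_z(y;\bZ)\,dm(y)\,dm(z).
\]
If $\bZ+y+z$ is admissible, the two factors are the same second difference of $F$, and their product is nonnegative. If not, the product is $u(z;\bZ)u(y;\bZ)$. It then vanishes unless $\bZ+y$ and $\bZ+z$ are both admissible, which forces $y$ and $z$ to overlap. In every case the integrand is at least
\[
-\tfrac12\big(u(z;\bZ)^2+u(y;\bZ)^2\big)\,\ind_{y\text{ and }z\text{ overlap}}.
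\]
Hence $\E[(D^*DF)^2]\geq(1-\kappa)\|DF\|_*^2\geq\frac12\E[F\,D^*DF]$, and this extends to all $F$ by density. The nonnegative self-adjoint operator $D^*D$ therefore has no spectrum in $(0,\frac12)$, which proves the lemma.
\end{proof}

\section{Estimation of recollisions}\label{sec:geom}

We now show that a single new particle rarely creates a collision in the backward free flow.

\begin{definition}
A point $(t,Z_k)\in[0,T]\times\mathbb{D}^k$ is \emph{good} if every pair $i\neq j$ satisfies
\begin{equation}\label{eq:good}
|v_i-v_j|\geq\e^{1/4}\qquad\text{and}\qquad d(x_i-\sigma v_i,\,x_j-\sigma v_j)\geq\e\quad\text{for all }\sigma\in[0,t].
\end{equation}
\end{definition}

The definition is symmetric in the particles, and every point is good when $k=1$. If $(t,Z_k)$ is good, so is $(s,Z_k(s))$ for $0\leq s\leq t$, where $Z_k(s):=(X_k-(t-s)V_k,V_k)$.

Let $i\leq k$ and $(v_*-v_i)\cdot\eta>0$. We define two configurations in which particles $i$ and $k+1$ touch with incoming velocities:
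\begin{itemize}
\item $Z_k^{i,-}$ is $Z_k$ with the additional particle $(x_i-\e\eta,v_*)$;
\item $Z_k^{i,+}$ is $Z_k$ with $v_i$ replaced by $v_i'$ and with the additional particle $(x_i+\e\eta,v_*')$.
\end{itemize}
Split the integral defining $\cC_i$ according to the sign of $(v_*-v_i)\cdot\eta$. Using scattering invariance on the positive part and $\eta\mapsto-\eta$ on the negative part, we get the usual form
\begin{equation}\label{eq:gainloss}
\cC_iu(Z_k)=\int\big(u(Z_k^{i,+})-u(Z_k^{i,-})\big)\,db_{v_i}.
\end{equation}

\begin{prop}\label{prop:geom}
Assume $T\leq R$. Let $(t,Z_k)$ be good, with $|v_j|\leq R$ for all $j$. For each $i\leq k$ and each sign,
\[
\int_0^tds\int\ind_{(s,\,Z_k(s)^{i,\pm})\text{ is not good}}\;db_{v_i}\leq k\,\e^{1/5}.
\]
\end{prop}

\begin{proof}
We write $\lesssim$ for an inequality up to a factor $R^C$. As $R$ is logarithmic in $\e$, it is enough to show that the integral is $\lesssim k\e^{1/4}$. The region $|v_*|>R$ contributes $\lesssim e^{-R^2/4}\leq\e$. We restrict to $|v_*|\leq R$, where all velocities are at most $2R$ and $db_{v_i}\lesssim d\eta\,dv_*$.

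\emph{Dangerous relative velocities.} For $y\in\R^d$ let $\Gamma(y)$ be the set of $\xi$ with $|\xi|\leq4R$ such that either $|\xi|<\e^{1/4}$, or
\[
|q-\sigma\xi|\leq2\e\quad\text{for some }\sigma\in[0,T]\text{ and some }q\in y+\mathbb{Z}^d\text{ with }|q|\geq\e^{1/2}.
\]
Only $\lesssim1$ points $q$ can occur, since $|q|\leq4RT+1$. Each confines $\xi$ to a cone of aperture $C\e^{1/2}$. Therefore
\begin{equation}\label{eq:cone}
|\Gamma(y)|\lesssim\e^{d/4}+\e^{(d-1)/2}\lesssim\e^{d/4}.
\end{equation}

\emph{Distribution of the new velocities.} Let $\bar v$ be one of $v_*$, $v_i'$, $v_*'$. We claim that for every Borel set $U\subset\R^d$,
\begin{equation}\label{eq:spread}
\int_{|v_*|\leq R}\ind_{\bar v\in U}\,d\eta\,dv_*\lesssim\int_U|v-v_i|^{1-d}\,dv\leq C|U|^{1/d}.
\end{equation}
The second inequality holds because a ball centered at $v_i$ is the worst case. The first is clear for $\bar v=v_*$. For the other two velocities write $v_*-v_i=a\eta+\xi$ with $\xi\perp\eta$ and $|a|,|\xi|\leq2R$. Then $v_i'=v_i+a\eta$ and $v_*'=v_i+\xi$, and the claim follows from the polar coordinate formulas
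\[
\int_{\Sp^{d-1}}\!\int_\R F(a\eta)\,da\,d\eta=2\int_{\R^d}\frac{F(v)}{|v|^{d-1}}\,dv,\qquad
\int_{\Sp^{d-1}}\!\int_{\eta^\perp}F(\xi)\,d\xi\,d\eta=|\Sp^{d-2}|\int_{\R^d}\frac{F(v)}{|v|}\,dv.
\]

\emph{The pair $(i,k+1)$.} Its relative position is $\pm\e\eta$ and its relative velocity $\xi$ is incoming, so $|\pm\e\eta-\sigma\xi|\geq\e$ for all $\sigma\geq0$. The pair can violate \eqref{eq:good} only through a small relative velocity or a periodic image, and then $\xi\in\Gamma(0)$. For fixed $\eta$, the vector $\xi$ is $v_*-v_i$ or its reflection across $\eta^\perp$. By \eqref{eq:cone} the contribution is $\lesssim\e^{d/4}$.

\emph{The other pairs.} A pair taken unchanged from $Z_k(s)$ satisfies \eqref{eq:good}. Any remaining pair consists of a particle $j\notin\{i,k+1\}$ and a particle within distance $\e$ of $x_i(s)$ whose velocity $\bar v$ is as in \eqref{eq:spread}. Let $y(s)$ be a continuous lift of $x_i(s)-x_j(s)$ to $\R^d$. It runs along a segment of length $\lesssim1$ at speed at least $\e^{1/4}$. Hence it is within $\e^{1/2}$ of $\mathbb{Z}^d$ for a total time $\lesssim\e^{1/4}$. At any other time, a violation of \eqref{eq:good} forces $\bar v\in v_j+\Gamma(y(s))$, which has measure $\lesssim\e^{1/4}$ in $(\eta,v_*)$ by \eqref{eq:cone} and \eqref{eq:spread}. It remains to sum over $j$.
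\end{proof}

\section{Treatment of the principal part}\label{sec:main}

We compare $f_1$ first with the solution of a truncated kinetic equation, and then with $e^{tL}g$.

\subsection{The truncated equation}

\begin{lemma}\label{lem:phi}
There is a function $\phi$ on $[0,T]\times\mathbb{D}$, bounded by $A$ and $A$-Lipschitz in $x$, which solves along free lines
\begin{equation}\label{eq:phi}
(\partial_t+v\cdot\nabla_x)\phi=\cL_0\phi+\chi\cL_1\phi,\qquad\phi(0)=g.
\end{equation}
\end{lemma}

\begin{proof}
The operator $\mathcal{K}:=\nu+\cL_0+\chi\cL_1$ has a signed kernel of total variation at most $\nu(v)+\lambda$. Equation \eqref{eq:phi} reads
\[
\phi(t,x,v)=e^{-\nu t}g(x-tv,v)+\int_0^te^{-\nu(t-s)}\,\mathcal{K}\phi\big(s,x-(t-s)v,v\big)\,ds,
\]
and we solve it by iteration. Since $e^{-\nu t}+\int_0^te^{-\nu(t-s)}(\nu+\lambda)e^{\lambda s}ds=e^{\lambda t}$, induction on $n$ shows that the absolute values of the first $n$ terms of the series add up to at most $e^{\lambda t}\sup|g|$. The series thus converges to a solution with this bound. The construction is linear and commutes with translations in $x$. Applied to $g(\cdot+y,\cdot)-g$, it gives the Lipschitz bound.
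\end{proof}

\subsection{Convergence of the marginals}

\begin{prop}\label{prop:conv}
If $T\leq R$, then $\|f_1(t)-\phi(t)\|_2\leq CA\,\e^{\exp(-CT)}$ for $t\in[0,T]$.
\end{prop}

Define on $[0,T]\times\mathbb{D}^k$
\[
r_k(t,Z_k):=\frac{f_k(t,Z_k)-\phi(t,z_1)}{2A},\qquad W(Z_k):=\sum_{i=1}^k\big(1+|v_i|^2\big),
\]
using the trace of $f_k$ at contact points. By \eqref{eq:hier} and Lemma \ref{lem:phi},
\begin{equation}\label{eq:apriori}
|r_k|\leq1\qquad\text{for all }k,\text{ at good and bad points alike.}
\end{equation}
Let $E(t)$ be the smallest constant such that $|r_k(t,Z_k)|\leq E(t)\,e^{W(Z_k)/8}$ for all $k\geq1$ and almost all $Z_k$ with $(t,Z_k)$ good. The proposition reduces to one short time estimate.

\begin{lemma}\label{lem:step}
Assume $T\leq R$. There is $\tau\in(0,1]$, depending only on $d$, such that
\[
E(t)^2\leq C\big(E(t_0)+\e^{1/5}\big)\qquad\text{whenever }0\leq t_0\leq t\leq\min(t_0+\tau,T).
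\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:conv}]
By \eqref{eq:init} and $k\leq W$ we have $E(0)\leq C\e$. The lemma then gives, by induction on $j$,
\[
E(t)\leq C'\e^{2^{-j}/5}\qquad\text{for }t\leq\min(j\tau,T),
\]
as soon as $C'\geq C$ and $C(C'+1)\leq C'^2$. We take $j=\lceil T/\tau\rceil$ and $k=1$. All points are then good, and $e^{(1+|v|^2)/8}$ belongs to $L^2(m)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:step}]
We first check that $\phi(t,z_1)$ almost solves the hierarchy \eqref{eq:hier}, written in the form \eqref{eq:gainloss}. Substitute it for $f_{k+1}$. The term $i=1$ becomes $\cL_0\phi(z_1)$, and the terms $i\geq2$ vanish. The last term becomes
\[
\chi(v_1)\int\big(\phi(x_1+\e\eta,v_*')-\phi(x_1-\e\eta,v_*)\big)\,db_{v_1},
\]
which is within $\e\lambda A$ of $\chi\cL_1\phi(z_1)$ by the Lipschitz bound.

Along almost every free line, there is no contact before a good point $(t,Z_k)$. We may therefore subtract \eqref{eq:phi} from \eqref{eq:hier} and integrate along this line:
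\begin{equation}\label{eq:duhamel}
|r_k(t,Z_k)|\leq|r_k(t_0,Z_k(t_0))|+\e\lambda+\sum_{i=1}^k\sum_\pm\int_{t_0}^tds\int\big(|r_{k+1}|+|\tilde r_{k+1}|\big)\big(s,Z_k(s)^{i,\pm}\big)\,db_{v_i}.
\end{equation}

On the interval $J:=[t_0,\min(t_0+\tau,T)]$ put
\[
\beta(t):=\frac18\Big(1+\frac{t-t_0}\tau\Big)\in\Big[\frac18,\frac14\Big].
\]
Let $N$ be the smallest constant such that, for all $k$, the bound $|r_k(t,Z_k)|\leq Ne^{\beta(t)W(Z_k)}$ holds at the good points with $t\in J$ of almost every free line. By \eqref{eq:apriori}, $N\leq1$. The same bound holds for $\tilde r_k$, since $W$ and goodness are symmetric.

Take a good point with $t\in J$ and write $W=W(Z_k)$. If some $|v_j|$ exceeds $R$, then $|r_k|\leq1\leq\e\,e^{W/8}$. Otherwise we use \eqref{eq:duhamel}. Its first two terms add up to at most $(E(t_0)+\e^{1/5})e^{W/8}$, and we split the integral in two parts.

Where $(s,Z_k(s)^{i,\pm})$ is not good, we use \eqref{eq:apriori} and Proposition \ref{prop:geom}. This part is at most $4k^2\e^{1/5}\leq C\e^{1/5}e^{W/8}$.

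Where it is good, we use the definition of $N$. Conservation of energy gives $W(Z_k^{i,\pm})=W+1+|v_*|^2$, and
\[
\sum_{i=1}^k\int e^{(1+|v_*|^2)/4}\,db_{v_i}\leq K_0W
\]
with $K_0\geq1$ depending only on $d$. This part is therefore at most
\[
4K_0N\int_{t_0}^tWe^{\beta(s)W}ds\leq32K_0\tau\,Ne^{\beta(t)W}.
\]

Choose $\tau:=1/(64K_0)$. We have shown that $N\leq E(t_0)+C\e^{1/5}+N/2$, so $N\leq2E(t_0)+C\e^{1/5}$. Finally we recover the initial weight by using \eqref{eq:apriori} once more: at good points with $t\in J$,
\[
|r_k|\leq|r_k|^{1/2}\leq\big(Ne^{W/4}\big)^{1/2}=N^{1/2}e^{W/8}.
\]
Hence $E(t)^2\leq N$.
\end{proof}

\subsection{Linearized Boltzmann equation}
It remains to remove the cutoff and collect the estimates.

\begin{proof}[Proof of Theorem \ref{thm:rate}]
By Lemma \ref{lem:phi}, the functions $\nu\phi$, $v\cdot\nabla_x\phi$ and $\partial_t\phi$ are bounded by $CA(1+|v|)$. So $\phi$ is a strong solution in $L^2(m)$ of $\partial_t\phi=L\phi-(1-\chi)\cL_1\phi$. The last term is bounded by $\psi_R$ and $e^{tL}$ is a contraction. Duhamel's formula and \eqref{eq:tail} give
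\[
\|\phi(t)-e^{tL}g\|_2\leq CTA\,\e^d.
\]

Let $\Delta$ be the left side of \eqref{eq:rate} and $\ell:=|\log\e|$. We combine the last bound with \eqref{eq:decomp} and Propositions \ref{prop:errors} and \ref{prop:conv}. Since $TA\leq e^{CT\sqrt\ell}$, there is $K\geq1$, depending only on $d$, such that
\begin{equation}\label{eq:final}
\Delta\leq C\exp\big(KT\sqrt\ell-e^{-KT}\ell\big)\qquad\text{provided }T\leq R.
\end{equation}
Suppose first that $\ell\geq e^{4KT}$. Then $T\leq\log\ell\leq R$, and
\[
KT\sqrt\ell\leq KTe^{-2KT}\ell\leq\tfrac12e^{-KT}\ell.
\]
Thus \eqref{eq:final} gives $\Delta\leq C\exp(-\frac12e^{-KT}\ell)\leq C\e^{\exp(-4KT)}$. If instead $\ell<e^{4KT}$, then $\e^{\exp(-4KT)}\geq1/e$, while $\Delta\leq3$ by \eqref{eq:L2}. In both cases \eqref{eq:rate} holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:L2} and the contraction property, the bilinear form
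\[
(g,h)\mapsto\E\big[\zeta^t_\e(h)\zeta^0_\e(g)\big]-\big\langle h,e^{tL}g\big\rangle
\]
has norm at most $3$ on $L^2(m)\times L^2(m)$, uniformly in small $\e$ and in $t$. By Theorem \ref{thm:rate} it tends to zero when $g$ is smooth with compact support, and such functions are dense in $L^2(m)$.
\end{proof}

\end{document}
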